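\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\wt}{\widetilde}
\newcommand{\db}{\overline{\partial}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title[Inverse problem for anisotropic elasticity in the plane]
{Inverse boundary problem for anisotropic elasticity and higher order operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the static Dirichlet-to-Neumann map of a plane anisotropic elastic body determines all six elastic moduli, with logarithmic stability, when the characteristic roots of the medium are simple and have small oscillation. Two of the moduli may vary by a large amount, and nothing is assumed known on the boundary. As a consequence, the inverse problem has a unique solution near a homogeneous medium if and only if the roots of that medium are simple. The uniqueness theorem also holds for anisotropic Kirchhoff--Love plates and for the leading coefficients of divergence form operators of any order $2m\geq4$.
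\end{abstract}

\subjclass[2020]{Primary 35R30, 74B05, 74K20, 35J40, 32W05.}
\keywords{Calder\'on problem, anisotropic elasticity, plate equation, Stroh formalism, Carleman weight.}

\maketitle

\section{Introduction}
Let a linearly elastic body with no material symmetry occupy a smooth bounded domain $\Omega\subset\R^2$. We list the strain of a displacement $v=(v_1,v_2)$ and the stress tensor $(\sigma^{ij})$ as vectors indexed by $0,1,2$:
\[
\epsilon(v)=(\partial_2v_2,\,-\partial_1v_2-\partial_2v_1,\,\partial_1v_1),\qquad
\sigma=(\sigma^{22},\,-\sigma^{12},\,\sigma^{11}).
\]
Hooke's law and the equilibrium equations then read
\begin{equation}\label{Elasticity}
\epsilon(v)=S(x)\sigma,\qquad \partial_2\sigma_0=\partial_1\sigma_1,\qquad \partial_2\sigma_1=\partial_1\sigma_2\quad\text{in }\Omega,
\end{equation}
where the compliance $S$ is a real symmetric positive definite $3\times3$ matrix function. Together with \eqref{Elasticity} we treat the operators
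\begin{equation}\label{Operator}
\mathcal L_Sw:=(-1)^m\sum_{i,j=0}^m\partial_1^{m-i}\partial_2^{i}\left(S_{ij}(x)\,\partial_1^{m-j}\partial_2^{j}w\right),\qquad m\geq2,
\end{equation}
with $S$ real, symmetric and positive definite of size $m+1$. For $m=2$ this is the anisotropic Kirchhoff--Love plate operator, and $S=\diag\binom mj$ gives $(-\Delta)^m$. Our aim is to recover every entry of $S$ from boundary measurements.

Questions of this kind go back to Calder\'on \cite{Cal}. Uniqueness for scalar conductivities was proved by Sylvester and Uhlmann \cite{SU} in dimensions $n\geq3$ and by Nachman \cite{Nac} in the plane. Anisotropic conductivities can be found only up to a diffeomorphism. In the plane, isothermal coordinates reduce them to scalar ones \cite{Syl}; for $n\geq3$ see the recent preprints \cite{Lin,OA1}. No such reduction is available for \eqref{Elasticity} or \eqref{Operator}, since these equations carry several conformal structures at once.

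We now describe the measurements. Dot products of complex vectors are bilinear. The Dirichlet-to-Neumann (D-N) map of \eqref{Elasticity} is the operator $\Lambda_S:H^{1/2}(\partial\Omega)^2\to H^{-1/2}(\partial\Omega)^2$ given by
\[
\langle\Lambda_S(v|_{\partial\Omega}),v'|_{\partial\Omega}\rangle=\int_\Omega S^{-1}\epsilon(v)\cdot\epsilon(v')\,\D x,
\]
where $v,v'\in H^1(\Omega)^2$ and $v$ solves \eqref{Elasticity}. For \eqref{Operator} the Dirichlet data of $w$ are its class $[w]\in H^m(\Omega)/H^m_0(\Omega)$. Writing $\nabla^mw=(\partial_1^{m-j}\partial_2^jw)_{j=0}^m$, we define the D-N map $\mathcal N_S$ from this quotient to its dual by
\[
\langle\mathcal N_S[w],[w']\rangle=\int_\Omega S\nabla^mw\cdot\nabla^mw'\,\D x,\qquad \mathcal L_Sw=0.
\]
Both Dirichlet problems are coercive, so both maps are well defined and symmetric.

The \emph{characteristic roots} of $S$ at $x$ are the zeros of
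\[
P_S(x,s)=\sum_{i,j=0}^mS_{ij}(x)s^{i+j}.
\]
In elasticity they are also called the Stroh eigenvalues. Since $P_S>0$ for real $s$, there are $m$ roots in the upper half-plane, and the others are their conjugates. Let $M\geq1$ and $\eta>0$.

\begin{assumption}\label{Assumption}
The matrix $S$ is smooth on $\overline\Omega$, with $S\geq M^{-1}I$ and $\|S\|_{C^6(\overline\Omega)}\leq M$. There are constants $s^0_1,\dots,s^0_m\in\CC$ with $|s_k^0-s_l^0|\geq M^{-1}$ for $k\neq l$, such that the roots in the upper half-plane can be numbered to satisfy
\[
|s_k(x)-s_k^0|\leq\eta,\qquad x\in\overline\Omega,\quad 1\leq k\leq m.
\]
\end{assumption}

\subsection{Statement of the main result}
The constants $s_k^0$ are not supposed to be known, and they may be different for the two media being compared.

\begin{theorem}\label{Main}
Let $m\geq2$ and $M\geq1$. There are $\eta,C>0$, depending only on $\Omega$, $m$ and $M$, with the following property. Let $S$ and $\wt S$ satisfy Assumption \ref{Assumption}, and let
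\[
\delta=\|\Lambda_S-\Lambda_{\wt S}\|\quad(\text{when }m=2)\qquad\text{or}\qquad\delta=\|\mathcal N_S-\mathcal N_{\wt S}\|.
\]
If $\delta=0$, then $S=\wt S$ on $\overline\Omega$. If $0<\delta<1$, then
\[
\|S-\wt S\|_{L^2(\Omega)}\leq C|\log\delta|^{-3/2}.
\]
\end{theorem}

The separation of the roots cannot be left out.

\begin{theorem}\label{Double}
Let $m=2$ and let $S_0$ be a constant positive definite matrix with a double root. Every $C^\infty$ neighbourhood of $S_0$ contains a compliance $S\neq S_0$ such that $S-S_0$ has compact support in $\Omega$ and $\Lambda_S=\Lambda_{S_0}$.
\end{theorem}

If a constant $S_0$ has simple roots, then a small $C^6$ ball around it satisfies the hypotheses of Theorem \ref{Main}. The two theorems therefore decide local uniqueness at every homogeneous plane medium.

\begin{corollary}\label{Corollary}
Let $S_0$ be a constant compliance. The map $S\mapsto\Lambda_S$ is injective on the smooth compliances in some $C^6(\overline\Omega)$ neighbourhood of $S_0$ if and only if the roots of $S_0$ are simple.
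\end{corollary}

\begin{remark}
Theorem \ref{Main} does not require $S$ to be close to a constant. For $m=2$, the energies
\[
a(x)\,S_0\sigma\cdot\sigma+b(x)(\sigma_0\sigma_2-\sigma_1^2)
\]
have the same roots as $S_0$ for all functions $a>0$ and $b$. On the other hand, we use the whole boundary, and we do not treat simple roots of large oscillation.
\end{remark}

Most earlier work on the elastic problem concerns isotropic media. In the plane, Nakamura and Uhlmann \cite{NU} determined nearly constant Lam\'e parameters, and Imanuvilov and Yamamoto \cite{IY} removed the smallness condition. Isotropic media have the double root $\I$, so these results are complementary to Theorem \ref{Main}. In three dimensions, Eskin and Ralston \cite{ER} proved uniqueness for a nearly constant shear modulus, and the general smooth isotropic case is treated in the preprints \cite{OA2,DD}.

For anisotropic media the closest work is that of Ikehata \cite{Ik1,Ik2}. He linearized the plate problem at a homogeneous tensor and related the injectivity of the linearization to the characteristic roots. The plate problem and the plane elastic problem are equivalent by a duality also due to Ikehata; see \cite{KMW}. The linearization does not have closed range, so the inverse function theorem gives no nonlinear conclusion. Corollary \ref{Corollary} is the nonlinear counterpart of his analysis. Piecewise homogeneous anisotropic bodies were considered in \cite{CHN}, and boundary determination from dynamic data in \cite{ISSW}. We know of no earlier theorem that recovers six independent smooth moduli of a plane body from static data.

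We claim no priority for the failure of uniqueness as such. A nonuniqueness result in anisotropic elasticity was given by Nakamura and Tanuma \cite{NT}, and the square-symmetric crystals used for Theorem \ref{Double} are those of the exact polycrystal formula of Lurie and Cherkaev \cite{LC}. That theorem is included to show that our condition on the roots is needed.

The plan of the proof loosely resembles that of Bhattacharyya and Kumar \cite{BK}. Building on \cite{Isa,KLU,BKS}, they recover lower order tensorial perturbations of $(-\Delta)^m$ in dimensions $n\geq3$. They double the domain by a reflection and construct solutions on the double from a Carleman weight that the reflection preserves. Their amplitudes are polynomials in the distance to the mirror, and the resulting moments detect the parts of a tensor that constant amplitudes miss.

In our setting the usual exponential solutions are not available, because a limiting weight would have to be harmonic for several conformal structures simultaneously. We therefore double the \emph{variable}. The reflection is $(x,y)\mapsto(y,x)$ and its mirror is the diagonal. We construct matrices $F(x,y)$ that solve the equation for $S$ in $x$ and the equation for $\wt S$ in $y$. On the product there is a reflection invariant weight which is plurisubharmonic for all the structures at once. An amplitude of degree one in $x-y$ then lets us prescribe $F$ on the diagonal, up to a term that the integral identity does not see and an error of size $h$. The parameter $h$ cannot tend to zero, but it can be taken comparable to $\|S-\wt S\|_{C^1}$, and this suffices.

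Two ingredients are borrowed. One is the Stroh formalism \cite{Tin}. The other is the use of $L^2$ estimates for $\db$ to correct an approximate extension from a totally real set, which is due to H\"ormander and Wermer \cite{HW} and, in weighted form, to Berndtsson \cite{Ber}. To our knowledge, kernels solving a different equation in each of two variables also play a role in \cite{OA1}; no result of that paper is used.

Section \ref{Sec_Prelim} contains the reduction to a first order system, the weight and the solvability result. In Section \ref{Sec_Proof} we construct the special solutions, insert them in the integral identity, and prove the two theorems.

\section{Preliminary results}\label{Sec_Prelim}
Translations and dilations do not change the roots, so we may suppose that
\[
\overline\Omega\subset B'=\{|x|<1/8\},\qquad B=\{|x|<1/4\}.
\]
Until Section \ref{Sec_Double}, $S$ and $\wt S$ satisfy Assumption \ref{Assumption} with $\eta$ small, and a tilde marks objects built from $\wt S$. The letters $c,C$ denote positive constants depending only on $\Omega$, $m$ and $M$. In particular they do not depend on $\eta$ or on the parameter $h$ introduced below.

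\subsection{Reduction to a first order system}
Put $s_{m+k}=\overline{s_k}$ and $s^0_{m+k}=\overline{s^0_k}$. By compactness, $|s_k|\leq C$ and $|\operatorname{Im}s_k|\geq c$. For small $\eta$ the $2m$ roots are thus separated by a distance $c$. Hence they are smooth and bounded in $C^6(\overline\Omega)$, and interpolation gives $\|s_k-s_k^0\|_{C^2(\overline\Omega)}\leq C\eta^{2/3}$.

We extend $S$ to $\overline B$ as follows. Fix a linear right inverse $\Sigma$ of the map $S\mapsto P_S$ from real symmetric matrices onto real polynomials of degree at most $2m$. Then
\begin{equation}\label{Extension}
S=S^\circ+\Sigma\Big(S_{mm}\prod_{k=1}^{m}(s-s_k)(s-\overline{s_k})\Big),\qquad P_{S^\circ}=0.
\end{equation}
Fix a real linear extension operator $\mathcal E:C^\infty(\overline\Omega)\to C^\infty(\overline B)$ that is bounded in every $C^j$ norm and preserves constants. Apply it to $S^\circ$, $\log S_{mm}$ and $s_1,\dots,s_m$, and define $S$ on $\overline B$ by \eqref{Extension}. The extension is real and symmetric, although it need not be positive definite outside $\Omega$. It satisfies
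\begin{equation}\label{Bounds}
\|S\|_{C^6(\overline B)}\leq C,\qquad S_{mm}\geq c,\qquad\|s_k-s_k^0\|_{C^2(\overline B)}\leq\varrho:=C\eta^{2/3}.
\end{equation}
We extend $\wt S$ in the same way and set
\begin{equation}\label{Tau}
\tau=\min\big\{\varrho,\ \|S-\wt S\|_{C^1(\overline\Omega)}\big\}.
\end{equation}

\begin{lemma}\label{Roots}
Let $s=s_k$ and $\wt s=\wt s_l$, where $1\leq k,l\leq2m$. Then either $|s(x)-\wt s(y)|\geq c$ for all $x,y\in B$, or $|\nabla s-\nabla\wt s|\leq C\tau$ in $B$.
\end{lemma}

\begin{proof}
Let $8c_1$ be a lower bound, depending only on $m$ and $M$, for the mutual distances within each of the families $(s_j^0)$ and $(\wt s_j^{\,0})$. We may suppose $\varrho\leq c_1/4$. If $|s_k^0-\wt s_l^{\,0}|\geq c_1$, the first alternative holds.

Otherwise the circle $|t-s_k^0|=4c_1$ stays at distance at least $2c_1$ from all the roots of both polynomials. It encloses only the root $s$ of $P_S$ and only the root $\wt s$ of $P_{\wt S}$. Thus
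\[
s-\wt s=\frac1{2\pi\I}\oint t\left(\frac{\partial_tP_S}{P_S}-\frac{\partial_tP_{\wt S}}{P_{\wt S}}\right)\D t,
\]
which gives $\|s-\wt s\|_{C^1(\overline\Omega)}\leq C\|S-\wt S\|_{C^1(\overline\Omega)}$. Since $\mathcal E$ is linear, $\|s-\wt s\|_{C^1(\overline B)}$ obeys the same bound. Also $|\nabla s-\nabla\wt s|\leq2\varrho$ by \eqref{Bounds}.
\end{proof}

Next we define the Stroh matrix $N(x)$. Write $U\in\CC^{2m}$ as $U=(\alpha,\beta)$, with $\alpha,\beta\in\CC^m$ indexed by $0,\dots,m-1$. Since $S_{mm}\neq0$, there is a unique $\sigma=\sigma(U)\in\CC^{m+1}$ with
\[
\sigma_j=\beta_j\quad(0\leq j<m),\qquad(S\sigma)_m=-\alpha_{m-1}.
\]
We put $NU=(\alpha',\beta')$, where
\begin{equation}\label{Stroh}
\beta'_j=\sigma_{j+1}\quad(0\leq j<m),\qquad\alpha'_j-\alpha_{j-1}=(S\sigma)_j\quad(0\leq j\leq m),
\end{equation}
with the convention $\alpha_{-1}=\alpha'_m=0$. Let $J(\alpha,\beta)=(\beta,\alpha)$, and let $e\in\CC^{2m}$ be the vector whose only nonzero entry is $\alpha_0=1$. In elasticity $e$ represents an infinitesimal rotation. We write
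\[
W=N-\wt N.
\]

\begin{lemma}\label{Algebra}
The following hold on $\overline B$.
\begin{enumerate}
\item[(a)] $N=G\diag(s_1,\dots,s_{2m})G^{-1}$, where $G$ and $G^{-1}$ are smooth and bounded by $C$ in $C^1$.
\item[(b)] $Ne$ is a constant vector independent of $S$; in particular $We=0$. The vectors $e,Ne,\dots,N^{2m-1}e$ span $\CC^{2m}$.
\item[(c)] $JN$ is symmetric. For all $U,\wt U\in\CC^{2m}$, with $\sigma=\sigma(U)$ and $\wt\sigma=\wt\sigma(\wt U)$,
\begin{equation}\label{Pointwise}
\wt U^TJWU=\wt\sigma\cdot(S-\wt S)\sigma.
\end{equation}
Moreover $\|S-\wt S\|\leq C\|W\|$ in each of the norms $L^2(\Omega)$ and $C^1(\overline\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s$ be a root and put $\sigma=(1,s,\dots,s^m)$. For $j<m$ set $\beta_j=s^j$ and define $\alpha_j$ recursively by $s\alpha_j-\alpha_{j-1}=(S\sigma)_j$. Then $\sum_{j<m}s^j(S\sigma)_j=s^m\alpha_{m-1}$, so $P_S(s)=0$ gives $(S\sigma)_m=-\alpha_{m-1}$. Hence $(\alpha,\beta)$ is an eigenvector with eigenvalue $s$. Take these $2m$ vectors as the columns of $G$. They are independent because the roots are distinct, and the bounds follow by compactness.

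(b) Since $m\geq2$, we have $\sigma(e)=0$. So the only nonzero entry of $Ne$ is $\alpha'_1=1$. In the ordering $\alpha_0,\dots,\alpha_{m-1},\beta_{m-1},\dots,\beta_0$, the matrix $N$ vanishes below its subdiagonal. The subdiagonal entries are $1,\dots,1,-S_{mm}^{-1},1,\dots,1$. Therefore $(e,Ne,\dots,N^{2m-1}e)$ is triangular and invertible.

(c) By \eqref{Stroh},
\begin{align*}
\wt U^TJNU-(\wt N\wt U)^TJU
&=\sum_{j<m}(\wt\sigma_j\alpha_j'-\wt\sigma_{j+1}\alpha_j)-\sum_{j<m}(\sigma_j\wt\alpha_j'-\sigma_{j+1}\wt\alpha_j)\\
&=\wt\sigma\cdot S\sigma-\sigma\cdot\wt S\wt\sigma.
\end{align*}
Taking the two matrices equal shows that $JN=N^TJ$, and likewise $J\wt N=\wt N^TJ$. This gives \eqref{Pointwise}. The map $U\mapsto\sigma(U)$ has a right inverse $R$, given by $\beta_j=\sigma_j$, $\alpha_{m-1}=-(S\sigma)_m$ and $\alpha_j=0$ otherwise. Thus $S-\wt S=\wt R^TJWR$, which proves the last assertion.
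\end{proof}

We shall work with the systems
\begin{equation}\label{Systems}
\partial_2U-\partial_1(NU)=0,\qquad\partial_2Z-\partial_1(Z\wt N)=0\qquad\text{in }B,
\end{equation}
for a column vector $U$ and a row vector $Z$. They are uniformly elliptic by Lemma \ref{Algebra}(a). If $\partial_2U-\partial_1(NU)=f$ in a disc $B(y,h)\subset B$, rescaling and the interior $W^{1,4}$ estimate give
\begin{equation}\label{Interior}
|U(y)|\leq Ch^{-1}\|U\|_{L^2(B(y,h))}+Ch\|f\|_{L^\infty(B(y,h))}.
\end{equation}
The same estimate holds for the second system.

\subsection{A Carleman weight on the doubled domain}
For $0<h\leq1/8$ define
\begin{equation}\label{Weight}
\varphi(x,y)=\left(1+\frac{|x+y|^2}{4}\right)\left(1+\frac{|x-y|^2}{h^2}\right),\qquad(x,y)\in B\times B.
\end{equation}
Fix roots $s=s_k$ and $\wt s=\wt s_l$, where $1\leq k,l\leq 2m$. By the existence of isothermal coordinates, each of the forms
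\[
\theta=\D x_1+s(x)\,\D x_2,\qquad\wt\theta=\D y_1+\wt s(y)\,\D y_2
\]
is of type $(1,0)$ for a structure of open Riemann surface on $B$. The product $X_{kl}=B\times B$ is a Stein surface with K\"ahler form
\[
\omega_{kl}=\I\,\theta\wedge\overline\theta+\I\,\wt\theta\wedge\overline{\wt\theta}.
\]
The associated metric is uniformly equivalent to the Euclidean one.

\begin{proposition}\label{PSH}
There is $c_0>0$, depending only on $\Omega$, $m$ and $M$, such that if
\begin{equation}\label{Range}
0<h\leq1/8,\qquad\varrho+\tau/h\leq c_0,
\end{equation}
then $\I\partial\db\varphi\geq c\,\omega_{kl}$ on $X_{kl}$ for all $1\leq k,l\leq2m$.
\end{proposition}

\begin{proof}
Let $\zeta\mapsto(x(\zeta),y(\zeta))$ be a holomorphic disc in $X_{kl}$. This means that
\[
x_{\bar\zeta}=\nu\,(-s(x),1),\qquad y_{\bar\zeta}=\wt\nu\,(-\wt s(y),1)
\]
for scalar functions $\nu,\wt\nu$. We must show that $\varphi_{\zeta\bar\zeta}\geq c(|\nu|^2+|\wt\nu|^2)$ along the disc.

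Apply $\partial_\zeta$ to the equation $(x_1)_{\bar\zeta}+s(x)(x_2)_{\bar\zeta}=0$. Since $x_{\zeta\bar\zeta}$ is real and $x_\zeta=\bar\nu(-\bar s,1)$, we obtain $x_{\zeta\bar\zeta}=|\nu|^2b(x)$, where the real vector $b$ is defined by
\[
b_1+sb_2=\bar s\,\partial_1s-\partial_2s.
\]
In the same way $y_{\zeta\bar\zeta}=|\wt\nu|^2\,\wt b(y)$. The vector $b$ is linear in $\nabla s$ over $\R$, with coefficients smooth in $s$. Hence $|b|,|\wt b|\leq C\varrho$ and
\[
|b(x)-\wt b(y)|\leq C|\nabla s(x)-\nabla\wt s(y)|+C\varrho|s(x)-\wt s(y)|.
\]
By \eqref{Bounds}, either alternative of Lemma \ref{Roots} now implies
\begin{equation}\label{Drift}
|b(x)-\wt b(y)|\leq C\big(\tau+\varrho|x-y|+\varrho|s(x)-\wt s(y)|\big).
\end{equation}

Use the coordinates $p=(x+y)/2$ and $q=x-y$, and put $d^2=h^2+|q|^2$. Then $h^2\varphi=(1+|p|^2)d^2$, with $|p|\leq1/4$ and $h\leq d\leq1$. The real Hessian of $h^2\varphi$ in a direction $(\dot p,\dot q)$ is
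\[
2(1+|p|^2)|\dot q|^2+8(p\cdot\dot p)(q\cdot\dot q)+2d^2|\dot p|^2\ \geq\ |\dot q|^2+d^2|\dot p|^2.
\]
The chain rule therefore gives
\begin{equation}\label{Chain}
h^2\varphi_{\zeta\bar\zeta}\geq|q_{\bar\zeta}|^2+d^2|p_{\bar\zeta}|^2-d^2|p_{\zeta\bar\zeta}|-3d\,|q_{\zeta\bar\zeta}|.
\end{equation}

Since $q_{\bar\zeta}=(\wt\nu\,\wt s(y)-\nu s(x),\ \nu-\wt\nu)$, we have
\begin{equation}\label{Transversal}
|\nu-\wt\nu|\leq|q_{\bar\zeta}|,\qquad|\nu|\,|s(x)-\wt s(y)|\leq C|q_{\bar\zeta}|,\qquad|\nu|\leq|p_{\bar\zeta}|+\tfrac12|q_{\bar\zeta}|.
\end{equation}
Put $H=|q_{\bar\zeta}|^2+d^2|\nu|^2$. By the last inequality, the two positive terms in \eqref{Chain} have sum at least $H/2$. From \eqref{Drift} and \eqref{Transversal},
\begin{align*}
|p_{\zeta\bar\zeta}|&\leq C\varrho\big(|\nu|^2+|q_{\bar\zeta}|^2\big),\\
|q_{\zeta\bar\zeta}|&\leq|\nu|^2|b(x)-\wt b(y)|+C\varrho\big||\nu|^2-|\wt\nu|^2\big|\\
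&\leq C(\tau+\varrho d)|\nu|^2+C\varrho|q_{\bar\zeta}|\big(|\nu|+|q_{\bar\zeta}|\big).
\end{align*}
As $h\leq d\leq1$, the two negative terms in \eqref{Chain} have total size at most $C(\varrho+\tau/h)H$. If $c_0$ is small, we conclude that
\[
\varphi_{\zeta\bar\zeta}\geq\frac{H}{4h^2}\geq\frac14\big(|\nu-\wt\nu|^2+|\nu|^2\big)\geq c\big(|\nu|^2+|\wt\nu|^2\big).\qedhere
\]
\end{proof}

\subsection{Solvability with weights}
We use the following form of H\"ormander's theorem \cite{Hor}; see \cite[Th\'eor\`eme 4.1]{Dem}.

\begin{theorem}[H\"ormander, Demailly]\label{L2}
Let $X$ be a Stein manifold of dimension $n$ with a K\"ahler form $\omega$. Let $\psi$ be a smooth real function with $\I\partial\db\psi\geq\kappa\omega$ for a constant $\kappa>0$. If $1\leq j\leq n$ and $f$ is a $\db$-closed $(n,j)$-form that is square integrable with respect to $e^{-\psi}\D V_\omega$, then $f=\db u$ for an $(n,j-1)$-form $u$ with
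\[
\int_X|u|^2e^{-\psi}\,\D V_\omega\leq\frac1{\kappa}\int_X|f|^2e^{-\psi}\,\D V_\omega.
\]
\end{theorem}

On $2m\times2m$ matrix functions $F(x,y)$ define
\[
T_1F=\partial_{x_2}F-\partial_{x_1}\big(N(x)F\big),\qquad T_2F=\partial_{y_2}F-\partial_{y_1}\big(F\wt N(y)\big).
\]
These operators commute, since they act in different variables and multiply from different sides. Write
\[
\|F\|_\lambda^2=\int_{B\times B}|F|^2\exp(-\lambda\varphi)\,\D x\,\D y.
\]

\begin{proposition}\label{Solvability}
There is $\lambda\geq1$, depending only on $\Omega$, $m$ and $M$, such that the following holds under \eqref{Range}. If $f_1,f_2\in L^2(B\times B)$ satisfy $T_1f_2=T_2f_1$, then there is $r$ with
\[
T_1r=f_1,\qquad T_2r=f_2,\qquad\|r\|_\lambda\leq C\big(\|f_1\|_\lambda+\|f_2\|_\lambda\big).
\]
If $f_1$ and $f_2$ are smooth, then $r$ is smooth in $B\times B$.
\end{proposition}

\begin{proof}
Put $\mathsf D_0r=(T_1r,T_2r)$ and $\mathsf D_1(f_1,f_2)=T_2f_1-T_1f_2$, so that $\mathsf D_1\mathsf D_0=0$. Replace every matrix function $F$ by $G(x)^{-1}F\,\wt G(y)$. By Lemma \ref{Algebra}(a), this changes norms by bounded factors. It turns $\mathsf D_j$ into $\mathsf d_j+Q_j$, where $Q_j$ is a pointwise linear map of norm at most $C$, and $\mathsf d_j$ acts on each entry separately. On the entry $(k,l)$,
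\[
\mathsf d_0u=(\ell_1u,\ell_2u),\qquad\mathsf d_1(f_1,f_2)=\ell_2f_1-\ell_1f_2,
\]
with $\ell_1u=\partial_{x_2}u-\partial_{x_1}(s_ku)$ and $\ell_2u=\partial_{y_2}u-\partial_{y_1}(\wt s_lu)$.

Let $\D x$ and $\D y$ denote the area forms of the two factors. Then
\begin{align*}
\D(u\,\theta\wedge\wt\theta)&=-(\ell_1u)\,\D x\wedge\wt\theta+(\ell_2u)\,\theta\wedge\D y,\\
\D(-f_1\,\D x\wedge\wt\theta+f_2\,\theta\wedge\D y)&=(\ell_2f_1-\ell_1f_2)\,\D x\wedge\D y.
\end{align*}
On $(2,j)$-forms on $X_{kl}$ one has $\D=\db$. So the entry $(k,l)$ of $\mathsf d_0,\mathsf d_1$ is exactly the $\db$ complex on these forms. By Proposition \ref{PSH}, Theorem \ref{L2} applies to every entry with the same weight $\psi=\lambda\varphi$ and with $\kappa=c\lambda$.

Let $f=(f_1,f_2)$ satisfy $\mathsf D_1f=0$. Then $\mathsf d_1f=-Q_1f$ is square integrable. Theorem \ref{L2} with $j=2$ gives $f'$ such that $\mathsf d_1f'=\mathsf d_1f$. With $j=1$ it then gives $u$ such that $\mathsf d_0u=f-f'$. For $\lambda\geq1$ these satisfy
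\[
\|f'\|_\lambda+\|u\|_\lambda\leq C\lambda^{-1/2}\|f\|_\lambda,
\]
with $C$ independent of $\lambda$. The residual $f-\mathsf D_0u=f'-Q_0u$ is again annihilated by $\mathsf D_1$. Fix $\lambda$ so large that its norm is at most $\frac12\|f\|_\lambda$. Repeating the construction on the successive residuals and summing the geometric series gives $r$.

Finally, $\mathsf D_0$ has smooth coefficients, and its symbol is injective because $N$ and $\wt N$ have no real eigenvalues. The last assertion follows from elliptic regularity.
\end{proof}

From now on $\lambda$ is fixed, and constants may depend on it.

\section{Proof of the main result}\label{Sec_Proof}
We first construct solutions on $B\times B$ with almost prescribed values on the diagonal. We then show that the boundary data control their integrals against $W$, and we choose $h$ in terms of the size of $W$. The last subsection proves Theorem \ref{Double} and is independent of the others.

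\subsection{Construction of special solutions}

\begin{proposition}\label{Special}
Assume \eqref{Range}, and let $a_0\in C_c^\infty(\Omega;\CC^{2m\times2m})$. There is a smooth solution of $T_1F=T_2F=0$ in $B\times B$ of the form
\begin{equation}\label{Ansatz}
F(x,y)=a_0(y)+(x_1-y_1)a_1(y)+(x_2-y_2)a_2(y)+e\,\xi(y)+r(x,y;h),
\end{equation}
where $\xi$ is a row vector, and
\begin{equation}\label{Remainder}
\left(\int_\Omega|r(y,y;h)|^2\,\D y\right)^{1/2}\leq Ch\|a_0\|_{H^2},\qquad
\|F\|_{L^2(B\times B)}\leq C\exp(Ch^{-2})\|a_0\|_{H^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal A=F-r$ be the amplitude in \eqref{Ansatz}, and put $\gamma=T_2\xi$. Since $Ne$ is constant, $T_1(e\,\xi(y))=0$. Hence
\begin{equation}\label{Errors}
\begin{aligned}
T_1\mathcal A&=a_2-N(x)a_1-(\partial_1N)(x)\Big(a_0+\sum_{j=1}^2(x_j-y_j)a_j\Big),\\
T_2\mathcal A&=T_2a_0+a_1\wt N-a_2+e\gamma+\sum_{j=1}^2(x_j-y_j)T_2a_j,
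\end{aligned}
\end{equation}
where functions without an argument are evaluated at $y$. Both expressions vanish on the diagonal if the following transport equations hold:
\begin{align}
a_2&=Na_1+(\partial_1N)a_0,\label{Transport1}\\
Na_1-a_1\wt N-e\gamma&=T_2a_0-(\partial_1N)a_0.\label{Transport2}
\end{align}

We claim that at each point the linear map $\Theta(a,\gamma)=Na-a\wt N-e\gamma$ is onto $\CC^{2m\times2m}$. Suppose that $\tr(K\Theta(a,\gamma))=0$ for all $(a,\gamma)$. Then $KN=\wt NK$ and $Ke=0$. It follows that $KN^je=\wt N^jKe=0$ for all $j$, and so $K=0$ by Lemma \ref{Algebra}(b). This proves the claim.

We solve \eqref{Transport2} for $(a_1,\gamma)$ with the right inverse $\Theta^*(\Theta\Theta^*)^{-1}$. This is a smooth function of the entries of $S$ and $\wt S$ as long as $S_{mm}\wt S_{mm}\neq0$, so it is bounded in $C^1(\overline B)$ by \eqref{Bounds}. We then define $a_2$ by \eqref{Transport1}. With $A(y)=\sum_{|\iota|\leq2}|\partial^\iota a_0(y)|$, the functions $a_1,a_2,\gamma$ and their first derivatives are bounded pointwise by $CA$.

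It remains to find $\xi$ with $T_2\xi=\gamma$. Since $T_1(e\gamma)=0$, Proposition \ref{Solvability} gives $r_0$ with $T_1r_0=0$ and $T_2r_0=e\gamma$. Put
\[
\xi(y)=\frac1{|B|}\int_Be^Tr_0(x,y)\,\D x.
\]
Then $T_2\xi=\gamma$, so $\xi$ is smooth in $B$ by ellipticity. Since $0\leq\varphi\leq Ch^{-2}$, we also have $\|\xi\|_{L^2(B)}\leq C\exp(Ch^{-2})\|a_0\|_{H^2}$.

Now set $f_j=-T_j\mathcal A$. These satisfy $T_1f_2=T_2f_1$. By \eqref{Errors}, \eqref{Transport1} and \eqref{Transport2},
\begin{equation}\label{Small}
|f_1(x,y)|+|f_2(x,y)|\leq C|x-y|\,A(y).
\end{equation}
Let $r$ be the solution given by Proposition \ref{Solvability}. Then $F=\mathcal A+r$ solves both equations. As $\lambda\varphi\geq|x-y|^2/h^2$,
\begin{equation}\label{Weighted}
\|r\|_\lambda^2\leq C\|a_0\|_{H^2}^2\int_{\R^2}|q|^2\exp(-|q|^2/h^2)\,\D q\leq Ch^4\|a_0\|_{H^2}^2.
\end{equation}
This and the bound for $\xi$ give the second estimate in \eqref{Remainder}.

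For the first estimate, fix $y\in\Omega$ and apply \eqref{Interior} to the columns of $r(\cdot,y)$. By \eqref{Small},
\[
|r(y,y)|^2\leq Ch^{-2}\int_{|x-y|<h}|r(x,y)|^2\,\D x+Ch^4A(y)^2.
\]
We have $\varphi\leq3$ where $|x-y|<h$. Integrating in $y$ and using \eqref{Weighted} completes the proof.
\end{proof}

\subsection{The integral identity}
Let $\delta$ be either of the two numbers in Theorem \ref{Main}.

\begin{lemma}\label{Identity}
Every smooth $F\in L^2(B\times B)$ with $T_1F=T_2F=0$ satisfies
\[
\left|\int_\Omega\tr\big(W(x)F(x,x)\big)\,\D x\right|\leq C\delta\|F\|_{L^2(B\times B)}.
\]
\end{lemma}

\begin{proof}
We begin with a product $F=U(x)Z(y)$ of solutions of \eqref{Systems}. Since $B$ is a disc, there are $\CC^m$-valued functions $u,g$ with $\partial_1(u,g)=U$ and $\partial_2(u,g)=NU$. By \eqref{Stroh}, $\sigma=\sigma(U)$ satisfies
\begin{equation}\label{Potentials}
\partial_2\sigma_j=\partial_1\sigma_{j+1}\quad(0\leq j<m),\qquad(S\sigma)_j=\partial_2u_j-\partial_1u_{j-1}\quad(0\leq j\leq m),
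\end{equation}
where $u_{-1}=u_m=0$.

By the first set of equations and repeated use of the Poincar\'e lemma, $\sigma=\nabla^mw$ for a function $w$ on $B$. By the second set, the sum $\sum_j\partial_1^{m-j}\partial_2^j(S\sigma)_j$ telescopes to zero, so $\mathcal L_Sw=0$. When $m=2$, \eqref{Potentials} also says that $v=(-u_1,u_0)$ solves \eqref{Elasticity} with stress $\sigma$. Subtract a polynomial of degree less than $m$ from $w$, and a constant from $v$, so that
\[
\|w\|_{H^m(B')}\leq C\|U\|_{L^2(B')},\qquad\|v\|_{H^1(B')}\leq C\|U\|_{L^2(B')}.
\]

Since $J\wt N$ is symmetric, $\wt U=JZ^T$ solves $\partial_2\wt U=\partial_1(\wt N\wt U)$. It yields $\wt\sigma,\wt w,\wt v$ in the same way. By \eqref{Pointwise} and the symmetry of the D-N maps,
\[
\int_\Omega ZWU\,\D x=\int_\Omega\wt\sigma\cdot(S-\wt S)\sigma\,\D x=\langle(\mathcal N_S-\mathcal N_{\wt S})[w],[\wt w]\rangle.
\]
When $m=2$, the middle integral also equals
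\[
\int_\Omega\big(\wt\sigma\cdot\epsilon(v)-\sigma\cdot\epsilon(\wt v)\big)\,\D x=\langle(\Lambda_{\wt S}-\Lambda_S)v|_{\partial\Omega},\wt v|_{\partial\Omega}\rangle.
\]
For either choice of $\delta$ we obtain
\begin{equation}\label{Products}
\left|\int_\Omega ZWU\,\D x\right|\leq C\delta\|U\|_{L^2(B')}\|Z\|_{L^2(B')}.
\end{equation}

We pass to a general $F$. The $L^2(B)$ solutions of the two systems \eqref{Systems} form closed subspaces, with orthonormal bases $(U_i)$ and $(Z_j)$. By \eqref{Interior} and Bessel's inequality,
\begin{equation}\label{Bergman}
\sum_i|U_i(x)|^2+\sum_j|Z_j(x)|^2\leq C,\qquad x\in B'.
\end{equation}
The function $F$ is fixed by the orthogonal projection onto the first subspace in $x$, and by the projection onto the second in $y$. Hence
\[
F(x,y)=\sum_{i,j}c_{ij}U_i(x)Z_j(y),\qquad\sum_{i,j}|c_{ij}|^2=\|F\|^2_{L^2(B\times B)}.
\]
By \eqref{Bergman} the series converges uniformly on $B'\times B'$, so it can be restricted to the diagonal and integrated term by term. Since $\tr(WU_iZ_j)=Z_jWU_i$, the lemma follows from \eqref{Products}, the Cauchy--Schwarz inequality and \eqref{Bergman}.
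\end{proof}

\subsection{Recovering the coefficients}

\begin{proof}[Proof of Theorem \ref{Main}]
\textbf{Step 1.}
Let $E=\|W\|_{H^{-2}(\Omega)}$, where $H^{-2}(\Omega)$ is the dual of $H^2_0(\Omega)$. If $E=0$, then $S=\wt S$ on $\overline\Omega$ by Lemma \ref{Algebra}(c). So we suppose that $E>0$.

Let $h$ satisfy \eqref{Range}, and insert the solution \eqref{Ansatz} in Lemma \ref{Identity}. On the diagonal it equals $a_0+e\xi+r$. The term $e\xi$ contributes nothing, because $We=0$. By \eqref{Remainder},
\[
\left|\int_\Omega\tr(Wa_0)\,\D x\right|\leq C\big(h\|W\|_{L^2(\Omega)}+\delta\exp(Ch^{-2})\big)\|a_0\|_{H^2}.
\]
Since $a_0\in C_c^\infty(\Omega)$ is an arbitrary matrix function,
\begin{equation}\label{Key}
E\leq Ch\|W\|_{L^2(\Omega)}+C\delta\exp(Ch^{-2}).
\end{equation}

\textbf{Step 2.}
We have $\|W\|_{H^6(\Omega)}\leq C$, and in particular $E\leq C$. We use the interpolation inequality
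\[
\|W\|_{H^j(\Omega)}\leq C\|W\|_{H^{-2}(\Omega)}^{(6-j)/8}\|W\|_{H^6(\Omega)}^{(2+j)/8},\qquad0\leq j\leq6.
\]
It follows from the same inequality on $\R^2$, since $\Omega$ has an extension operator bounded on all these spaces simultaneously \cite{Ryc}. Take $j=0$ and $j=3$, and use $H^3(\Omega)\subset C^1(\overline\Omega)$ and Lemma \ref{Algebra}(c). This gives
\begin{equation}\label{Interpolated}
\|W\|_{L^2(\Omega)}\leq CE^{3/4},\qquad\|S-\wt S\|_{C^1(\overline\Omega)}\leq CE^{3/8}.
\end{equation}
By the definition \eqref{Tau} of $\tau$,
\begin{equation}\label{TauBound}
\tau\leq\varrho^{1/3}\|S-\wt S\|_{C^1(\overline\Omega)}^{2/3}\leq C\varrho^{1/3}E^{1/4}.
\end{equation}

\textbf{Step 3.}
Choose $h=c_2E^{1/4}$. By \eqref{Interpolated} we can fix $c_2>0$, depending only on $\Omega$, $m$ and $M$, so that $h\leq1/8$ and the first term on the right of \eqref{Key} is at most $E/2$. By \eqref{TauBound},
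\[
\varrho+\tau/h\leq\varrho+Cc_2^{-1}\varrho^{1/3}.
\]
We now fix $\eta$ so small that the right side is at most $c_0$. Then \eqref{Range} holds, and \eqref{Key} yields
\[
E\leq C\delta\exp(CE^{-1/2}).
\]
This is impossible if $\delta=0$, which proves uniqueness.

Since $E$ is bounded, the same inequality gives $\delta\geq\exp(-CE^{-1/2})$ with a larger $C$. For $0<\delta<1$ this means $E\leq C|\log\delta|^{-2}$. By Lemma \ref{Algebra}(c) and \eqref{Interpolated},
\[
\|S-\wt S\|_{L^2(\Omega)}\leq CE^{3/4}\leq C|\log\delta|^{-3/2}.\qedhere
\]
\end{proof}

\subsection{The case of a double root}\label{Sec_Double}
At a double root the solutions contain the bianalytic expressions $\bar zf(z)+g(z)$, which are the amplitudes of \cite{BK} for the biharmonic operator. They fill out whole Fourier modes, and this leaves room for an invisible inclusion.

\begin{proof}[Proof of Theorem \ref{Double}]
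\textbf{Step 1.}
We reduce to an isotropic $S_0$. Under a linear substitution $x=Lx'$, $v'(x')=L^Tv(Lx')$, the strain matrix $\mathsf e$ becomes $L^T\mathsf eL$. Pulling back the energy thus gives another system of the form \eqref{Elasticity}, and equality of D-N maps is preserved. The quartic form $\sum S_{ij}\xi_1^{4-i-j}\xi_2^{i+j}$ changes by the induced substitution of covectors, up to a positive factor.

Let $s^0$ be the double root in the upper half-plane, and choose $L$ so that $x_1'+\I x_2'=x_1+s^0x_2$. The new polynomial is $a(1+s^2)^2$ with $a>0$. Comparing coefficients, the new energy has the form
\[
a(\sigma_0+\sigma_2)^2-a'(\sigma_0\sigma_2-\sigma_1^2).
\]
It depends only on the trace and determinant of the stress, so it is isotropic.

\textbf{Step 2.}
Use the complex notation $z=x_1+\I x_2$, $v=v_1+\I v_2$, $\partial=\partial_z$, $\db=\partial_{\bar z}$, and put
\[
t_0=\tfrac12(\sigma^{11}+\sigma^{22}),\qquad t=\tfrac12(\sigma^{11}-\sigma^{22})+\I\sigma^{12}.
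\]
The equilibrium equations become $\db t_0+\partial t=0$, and $\sigma\cdot\epsilon(v)=t_0\dv v+2\operatorname{Re}(\bar t\,\db v)$. The isotropic law $S_0$ is the case $b=0$ of
\begin{equation}\label{Law}
t_0=\frac{2\mu}{\varkappa-1}\dv v,\qquad t=2\mu(1+K)(1-\varkappa K)^{-1}\db v,\qquad K\zeta=b(z)\bar\zeta,
\end{equation}
for some constants $\mu>0$ and $\varkappa>1$. The map $K$ is symmetric on $\CC=\R^2$, with eigenvalues $\pm|b|$. So \eqref{Law} defines a symmetric positive definite compliance $S$ whenever $|b|<1/\varkappa$, and $S\neq S_0$ wherever $b\neq0$.

Suppose that
\begin{equation}\label{Kolosov}
\db\Psi=\partial\Phi,\qquad\db\Phi=b\,\partial\Psi,
\end{equation}
and put $2\mu v=\varkappa\Phi-\overline\Psi$ and $g=\Phi+\overline\Psi$. Then $\mu\dv v=(\varkappa-1)\operatorname{Re}\partial\Phi$, so $t_0=2\operatorname{Re}\partial\Phi=\partial g$. With $\zeta=-\overline{\partial\Psi}$ we have $2\mu\db v=(1-\varkappa K)\zeta$, so $t=(1+K)\zeta=-\db g$. Hence $v$ is an equilibrium displacement for $S$.

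For $b=0$, the solutions of \eqref{Kolosov} are the pairs with $\Phi$ and $\Psi-\bar z\Phi'$ holomorphic. Every equilibrium displacement for $S_0$ in a disc arises from such a pair; this is the Kolosov--Muskhelishvili representation \cite{Mus}.

\textbf{Step 3.}
After a translation, the closure of a disc $D=\{|z|<R\}$ lies in $\Omega$. Write $z=\rho\exp(\I\vartheta)$ and take
\[
b=\beta(\rho)\exp(4\I\vartheta),\qquad0\neq\beta\in C_c^\infty((0,R);\R),
\]
with $\beta$ so small that $S$ lies in the given neighbourhood. We claim that each polynomial solution of \eqref{Kolosov} with $b=0$ agrees, near $\partial D$ and outside $D$, with a smooth solution of \eqref{Kolosov} for this $b$ on the whole plane.

The system is linear over $\CC$, so it suffices to treat a basis. The pairs $(\Phi,\Psi)=(1,0)$ and $(z,\bar z)$ solve it for every $b$. The remaining basis elements are
\begin{equation}\label{Modes}
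\big(z^{k+1},(k+1)\bar zz^k\big),\qquad\big(0,z^{k-1}\big),\qquad k\geq1.
\end{equation}
Both have the form $\Phi=\phi(\rho)\exp(\I(k+1)\vartheta)$, $\Psi=\psi(\rho)\exp(\I(k-1)\vartheta)$. For such pairs \eqref{Kolosov} becomes
\[
\psi'-\frac{k-1}\rho\psi=\phi'+\frac{k+1}\rho\phi,\qquad
\phi'-\frac{k+1}\rho\phi=\beta\Big(\psi'+\frac{k-1}\rho\psi\Big).
\]
Since $\beta\neq1$, this is a regular linear system of ordinary differential equations on $\rho>0$, with a two-dimensional solution space. Continue either pair in \eqref{Modes} inward from $\rho=R$. Near the origin $\beta=0$, and there the two pairs \eqref{Modes} span the solution space. The continued solution is therefore a polynomial near the origin, which proves the claim.

\textbf{Step 4.}
By Step 3, the D-N maps of $S$ and $S_0$ for the disc $D$ agree on the boundary values of the displacements given by polynomial pairs. Let $v$ be any solution for $S_0$ in $\Omega$. Truncating the Taylor series of its two holomorphic potentials on a slightly larger disc approximates $v$ in $H^1(D)$ by such displacements. By continuity, the two maps also agree on $v|_{\partial D}$.

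Replace $v$ inside $D$ by the solution for $S$ with the same boundary values. The tractions match on $\partial D$, so the result is a solution for $S$ in $\Omega$. It equals $v$ outside $D$, where $S=S_0$. Hence $\Lambda_S=\Lambda_{S_0}$.
\end{proof}

\end{document}
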